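# Localization at every spectral edge for lattice random magnetic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nearest-neighbour magnetic Laplacian with no potential. The randomness consists of i.i.d. fluxes on $\mathbb Z^2$, or of i.i.d. edge phases on $\mathbb Z^d$, $d\ge2$, with an arbitrary bounded density. We prove exponential dynamical localization at every edge of the spectrum, including the edges of internal gaps. We also prove a Wegner estimate, linear in the volume and in the energy width, at every energy except the band centre, where it is false. Both results cover the standard random flux model with uniform fluxes. The proof uses the eigenfunction correlator argument of Joye, Schaefer and Warzel. The spectral averaging it requires comes from a new lower bound on the current of local solutions.

## 1. Introduction

### 1.1 Models

Let $d\ge 2$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$. Given phases $\theta_{xy}=-\theta_{yx}\in\mathbb T$ on the edges of $\mathbb Z^d$, set
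$$(H\psi)(x)=\sum_{y\sim x}e^{i\theta_{xy}}\psi(y).$$
The magnetic Laplacian is $2d-H$. We orient each edge as $e=(x,x+\mathbf e_j)$ and write $\theta_e$ for its phase. The *flux* through a cycle is the sum of the phases along it.

Let $\rho$ be any bounded probability density on $\mathbb T$. Densities are always taken with respect to normalized Haar measure. We consider two models.

* **Flux model.** Here $d=2$, and the fluxes $\omega_f$ through the plaquettes $f$ are i.i.d. with density $\rho$.
* **Phase model.** Here $d\ge2$ and $\theta_e=\theta^0_e+\omega_e$, where the $\omega_e$ are i.i.d. with density $\rho$. The background $\theta^0$ is deterministic and has periodic plaquette fluxes. Any constant magnetic field is allowed.

For $d=2$ and $\rho\equiv1$, both reduce to the standard random flux model.

The spectrum of $H$ is almost surely a deterministic set $\Sigma=-\Sigma$. A *spectral edge* is a finite endpoint of a component of $\mathbb R\setminus\Sigma$. The points $\pm\max\Sigma$ are always edges. Internal edges occur, for example, for weak random perturbations of a Hofstadter operator with open gaps.

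For $\Omega\subset\mathbb Z^d$, let $H_\Omega$ be the restriction of $H$ to $\ell^2(\Omega)$, and put $G_\Omega(x,y;E)=\langle\delta_x,(H_\Omega-E)^{-1}\delta_y\rangle$. We write $|x|$ for the maximum norm, $\Lambda_r(x)=\{y:|y-x|\le r\}$ and $\Lambda_r=\Lambda_r(0)$. A *box* is a product of integer intervals.

### 1.2 Previous results

Band-edge localization is expected to hold for general random magnetic fields; see Erdős's survey [9, §5.2]. The main obstacle is that eigenvalues are not monotone in the disorder. On the lattice, the following is known.

* Nakamura [17] proved Lifshitz tails for random fluxes on $\mathbb Z^2$.
* Klopp, Nakamura, Nakano and Nomura [13] proved localization at the outer edges on $\mathbb Z^2$ when the plaquettes are paired into dominoes, each with total flux exactly zero.
* Erdős and Hasler [10] treated independent fluxes on $\mathbb Z^2$ with a $C^2$ density that **vanishes near $0$ and near $\pi$**. For intervals $I$ in a compact subset of $\{|E|>2\sqrt2\}$ they proved $\mathbb E\operatorname{tr}1_I(H_\Lambda)\le C|I|\,|\Lambda|^4$. They deduced localization at the outer edges, assuming also that $\pm\operatorname{dist}(0,\operatorname{supp}\rho)\in\operatorname{supp}\rho$. They asked how far the energy range of the Wegner estimate can be extended. Their continuum results are in [11].

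To my knowledge, [10] is the best previous result. It leaves open the uniform flux model, weak fields fluctuating around zero, internal edges, and all $d\ge3$. The recent advances [14, 18] concern random scalar potentials and do not cover these operators.

### 1.3 New results

Both theorems hold for both models and every bounded density $\rho$.

**Theorem 1 (Wegner estimate).** *For every $\delta>0$ there are $\ell,C<\infty$ with the following property. For every box $\Lambda$ whose sides have at least $\ell$ points, all $x,y\in\Lambda$, $|E|\ge\delta$, $t>0$, and every Borel set $I\subset\{|E|\ge\delta\}$,*
$$\mathbb P\big(|G_\Lambda(x,y;E)|>t\big)\le \frac Ct,\qquad \mathbb E\operatorname{tr}1_I(H_\Lambda)\le C\,|I|\,|\Lambda| .$$

In particular, the density of states is locally bounded on $\mathbb R\setminus\{0\}$. The energy $0$ must be excluded from Theorem 1: the spectrum of $H_\Lambda$ is symmetric, so $0$ is always an eigenvalue when $|\Lambda|$ is odd. This settles the question of [10] on the energy range of the Wegner estimate.

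**Theorem 2 (localization).** *For every spectral edge $E_*$ there are an open interval $I\ni E_*$ and constants $C,c>0$ such that, for all $x,y\in\mathbb Z^d$,*
$$\mathbb E\Big[\sup_{\|F\|_\infty\le1}\big|\langle\delta_x,F(H)1_I(H)\delta_y\rangle\big|\Big]\le Ce^{-c|x-y|}.$$
*The supremum is over Borel functions, so it includes $F(H)=e^{-itH}$ for all $t$. Almost surely, the range of $1_I(H)$ has an orthonormal basis of exponentially decaying eigenfunctions.*

No claim is made about localization in the interior of the bands.

### 1.4 Method

The strategy comes from the work of Joye, Schaefer and Warzel on quantum walks [12, Theorem 1], which adapts an earlier self-adjoint argument inspired by [1]. One expresses an eigenfunction at $x$ through the Green function of a box around $x$. One then averages the eigenvalue using only the randomness near a distant site $y$, conditionally on that box. No rank-one structure is needed. We give the argument in Section 7.

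It requires two inputs: conditional spectral averaging and decay of fractional moments. We derive both from Theorem 3 below. That theorem says that, for generic phases, every local solution at nonzero energy carries a current, whatever its boundary values. Since the current is the derivative of the energy with respect to a phase, this yields spectral averaging (Section 4). On the other hand, an approximate eigenfunction at a spectral edge can carry almost no current. This yields the initial-scale estimate without identifying the configurations that produce the edge (Section 5).

Several other ideas are borrowed.

* Using currents, and the fact that flux through a cycle forces a current, is due to Erdős and Hasler [10, 11]. Our new point is to handle solutions that nearly vanish somewhere on every cycle.
* Our counting on forests is related to work on eigenvalues of covering graphs [4, 15].
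* Inequality (4.1) is the cone property of [16].
* Section 6 follows the fractional moment method [2, 3], with a comparison of moments of rational functions in the spirit of [8].

## 2. Preliminaries

All our conclusions are gauge invariant. In the flux model we choose any phases with the given fluxes, and then apply a gauge transformation with i.i.d. uniform angles. The phases in a box then have joint density $\prod_f\rho(\omega_f)$, where $f$ runs over the plaquettes of the box. So in both models any finite set of phases has a bounded joint density.

Conjugation by $(-1)^{x_1+\dots+x_d}$ sends $H$ to $-H$. This gives the spectral symmetry used above.

### 2.1 The spectrum

Call a configuration *allowed* if all its variables $\omega$ lie in $\operatorname{supp}\rho$. Define $\Sigma$ as the closure of the union of the spectra of all allowed configurations.

**Lemma 2.1.** *Almost surely $\sigma(H)=\Sigma$. The energy $0$ is not a spectral edge.*

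*Proof.* Almost every configuration is allowed, so $\sigma(H)\subset\Sigma$. Conversely, take a finitely supported approximate eigenvector for an allowed configuration, and a box containing a neighbourhood of its support. By independence, almost surely the phases in that box recur in some translate, up to gauge and to any given accuracy. Applying this to a countable dense set of energies gives $\Sigma\subset\sigma(H)$.

If $0$ were an edge, it would be isolated in $\Sigma$ by symmetry, and hence almost surely an eigenvalue. We exclude this as in [7]. Let $P$ project onto $\ker H$. The function $x\mapsto\mathbb EP(x,x)$ would be periodic and nonzero, so $\mathbb E\operatorname{tr}(1_{\Lambda_L}P)\ge cL^d$ for large $L$. But the values on $\Lambda_L$ of a solution of $H\psi=0$ are determined by its values on $\Lambda_L\setminus\Lambda_{L-2}$. So $1_{\Lambda_L}P$ has rank $O(L^{d-1})$, a contradiction. ∎

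### 2.2 Tiles

Cut each coordinate axis into intervals having between $\ell$ and $2\ell$ points. Products of these intervals are *tiles*, and a *domain* is a finite union of tiles. Every box whose sides have at least $\ell$ points is a domain for some such tiling. All constants below are independent of the tiling.

A *bulk edge* of a tile is an edge with an endpoint all of whose neighbours lie in the tile. Its phase is a *bulk phase*. For a finite set $\mathcal T$ of tiles, $\mathbb E_{\mathcal T}$ denotes the conditional expectation over their bulk phases, given all other phases.

**Lemma 2.2.** *For every sufficiently large $\ell$ there is $M<\infty$ such that the following hold.*

*(a) Given all other phases, the bulk phases of $\mathcal T$ have a joint density bounded by $M^{|\mathcal T|}$.*

*(b) Let $B$ be a box whose sides have at least $\ell$ points. Suppose $X\ge0$ depends only on edges inside $B$, and $Y\ge0$ depends only on finitely many edges inside $\mathbb Z^d\setminus B$. Then $\mathbb E[XY]\le9\,\mathbb EX\,\mathbb EY$.*

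*Proof.* For the phase model both claims follow from independence. Consider the flux model. We have $\sup_{j\ne0}|\hat\rho(j)|<1$ and $\sum_j|\hat\rho(j)|^2<\infty$. Hence the convolution powers satisfy $\frac12\le\rho^{*k}\le\frac32$ for all large $k$.

(a) The bulk phases of different tiles are conditionally independent. Let $T$ be a tile with $k$ plaquettes and with flux $\Phi$ through its perimeter. Under Haar measure on its bulk phases, its plaquette fluxes are uniform subject to having sum $\Phi$. The conditional density of its bulk phases is therefore
$$\frac{\prod_{f\subset T}\rho(\omega_f)}{\rho^{*k}(\Phi)}\le2\|\rho\|_\infty^k.$$

(b) Work in a large box, and integrate out the edges joining $B$ to its complement. The plaquettes containing these edges form a closed chain, so they contribute a factor $\rho^{*k}(\cdot)\in[\frac12,\frac32]$. The remaining factors form a product $f_1f_2$, where $f_1$ depends on edges inside $B$ and $f_2$ on edges outside. Put $N_i=\int f_i$. Then $N_1N_2\ge\frac23$, and
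$$\mathbb EX\ge\tfrac12N_2\!\int\! Xf_1,\qquad \mathbb EY\ge\tfrac12N_1\!\int\! Yf_2,\qquad \mathbb E[XY]\le\tfrac32\!\int\! Xf_1\!\int\! Yf_2 .$$
These inequalities give the claim. ∎

### 2.3 Polynomials

For a trigonometric polynomial $p$, let $\|p\|$ be the largest modulus of a coefficient.

**Lemma 2.3.** *Let $p\not\equiv0$ be a trigonometric polynomial on $\mathbb T^n$, of degree at most $D\ge1$ in each variable. For $0<t<1/(2D)$,*
$$\int_{\mathbb T^n}|p|^{-t}\le C(D,t)^n\|p\|^{-t}.$$

*Proof.* For $n=1$ write $|p(\theta)|=|a|\prod_j|e^{i\theta}-\zeta_j|$, with at most $2D$ factors. Then $\|p\|\le|a|\prod_j(1+|\zeta_j|)$. The claim follows from Hölder's inequality, since
$$\sup_{\zeta\in\mathbb C}\int_{\mathbb T}\Big(\frac{1+|\zeta|}{|e^{i\theta}-\zeta|}\Big)^{2Dt}<\infty .$$
For general $n$, expand $p$ in the last variable. One of the resulting coefficients, $q(\theta_1,\dots,\theta_{n-1})$, has $\|q\|=\|p\|$. The integral over $\theta_n$ is at most $C|q|^{-t}$, and we conclude by induction. ∎

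We also use these standard facts about semialgebraic sets [5].

* Sets defined by polynomial inequalities and quantifiers over real variables are semialgebraic.
* The graph of a semialgebraic function on $\mathbb R^N$ lies in the zero set of a nonzero polynomial.
* Projections do not increase dimension. If a projection of a semialgebraic set has dimension at most $a$ and all fibres have dimension at most $b$, then the set has dimension at most $a+b$.

## 3. Local solutions carry current

Fix $0<\delta\le 2d$ and put $K=\{E:\delta\le|E|\le2d+1\}$. The *current* of $\psi$ on the edge $e=(x,y)$ is
$$J_e(\psi)=\langle\psi,(\partial_{\theta_e}H)\psi\rangle=-2\operatorname{Im}\big(\overline{\psi(x)}e^{i\theta_{xy}}\psi(y)\big).$$

Fix an even integer $R=R(d)$ such that
$$(5/4)^{R/2}>(2R+1)^d. \tag{3.1}$$
Let $m_y=m_y(\theta)$ be the largest number in $[0,1]$ such that
$$\sum_{e\subset\Lambda_R(y)}|J_e(\psi)|\ \ge\ m_y\,|\psi(y)|^2 \tag{3.2}$$
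whenever $E\in K$ and $\psi:\Lambda_R(y)\to\mathbb C$ satisfies $(H-E)\psi=0$ on $\Lambda_{R-1}(y)$. No bound is imposed on the other values of $\psi$. The number $m_y$ is gauge invariant and depends only on the phases in $\Lambda_R(y)$.

**Theorem 3.** *There are $C,\kappa>0$, depending only on $d$ and $\delta$, such that $\operatorname{Haar}\{m_y\le\varepsilon\}\le C\varepsilon^\kappa$ for all $\varepsilon>0$.*

*Proof.* Take $y=0$, and let $N$ be the number of edges in $\Lambda_R$. Steps 1–4 show that $m_0>0$ almost everywhere on $\mathbb T^N$. Step 5 makes this quantitative.

Discard the null set on which some cycle in $\Lambda_R$ has flux $0$ or $\pi$. Let $\theta$ be a remaining configuration with $m_0(\theta)=0$.

**Step 1: limiting equations.** There are solutions $\psi_k$ at energies $E_k\in K$ with $\psi_k(0)=1$ and $J_e(\psi_k)\to0$ for every $e$. Pass to a subsequence along which $E_k\to E\in K$ and each $|\psi_k(v)|$ converges in $[0,\infty]$. Put
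$$S=\{v\in\Lambda_R:\lim_k|\psi_k(v)|>0\}.$$
Then $0\in S$. Pass to a further subsequence so that, for all $v,w\in S$, the phase $\psi_k(v)/|\psi_k(v)|$ converges to some $u_v$, and the ratio $|\psi_k(v)|/|\psi_k(w)|$ converges in $[0,\infty]$. Note that $u_0=1$.

Say that $v$ and $w$ have the same *order* if this last limit lies in $(0,\infty)$. This splits $S$ into classes, which are totally ordered by size. Choose a representative in each class. For $v\in S$ with representative $v^*$, put
$$r_v=\lim_k|\psi_k(v)|/|\psi_k(v^*)|\in(0,\infty).$$

Let $x\in\Lambda_{R-1}$, and suppose that $x$ or one of its neighbours lies in $S$. Let $M(x)$ be the set of sites of highest order in $S\cap(\{x\}\cup\{v:v\sim x\})$. Divide the equation at $x$ by $|\psi_k(v^*)|$, where $v^*$ represents that order, and let $k\to\infty$. We get
$$\sum_{v\in M(x)}h_{xv}\,r_vu_v=0,\qquad h_{xx}=-E,\quad h_{xv}=e^{i\theta_{xv}}\ \ (v\sim x). \tag{3.3}$$
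Since $E\ne0$, every term is nonzero. Hence $|M(x)|\ge2$.

If $v,w\in S$ are adjacent, then $|\psi_k(v)\psi_k(w)|$ stays bounded below while the current tends to zero. Therefore
$$\sigma_{vw}:=\overline{u_v}\,e^{i\theta_{vw}}u_w\in\{1,-1\}. \tag{3.4}$$

**Step 2: a cube with a small boundary layer.** By (3.1), there is $j\in\{0,2,\dots,R-2\}$ such that the sets $S_0=S\cap\Lambda_j$ and $S_1=S\cap\Lambda_{j+2}$ satisfy
$$|S_1|<\tfrac54|S_0|. \tag{3.5}$$
Let $A$ be the set of edges with both ends in $S_1$. Let $Z$ be the set of sites outside $S$ that are adjacent to $S_0$. For every $x\in S_0\cup Z$, equation (3.3) holds and $M(x)\subset S_1$. Write $Z=Z_2\cup Z_3$, according to whether $|M(x)|=2$ or $|M(x)|\ge3$.

Counting pairs $(v,w)$ with $v\in S_0$ and $w\sim v$ gives $2d|S_0|\le2|A|+2d|Z|$. Since $d\ge2$, it follows that
$$|A|+2|Z|\ge2|S_0|. \tag{3.6}$$

**Step 3: constraints on the moduli.** If $x\in Z_2$ and $M(x)=\{v,w\}$, then (3.3) says
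$$r_v=r_w,\qquad \overline{u_v}\,e^{i\theta_{vx}}e^{i\theta_{xw}}u_w=-1. \tag{3.7}$$
Form a multigraph on $S_1$ from the edges in $A$, together with one *link* between the two sites of $M(x)$ for each $x\in Z_2$.

This multigraph is a forest. Indeed, a cycle in it would give a lattice cycle on replacing each link by the two-edge path through its site $x$. By (3.4) and (3.7), that lattice cycle would have flux $0$ or $\pi$, which we have excluded.

Contract all links. We obtain a forest $\Gamma$ with edge set $A$ and with $|S_1|-|Z_2|$ vertices. Write $[v]$ for the image of $v$ in $\Gamma$. By (3.7), $r$ is a function on the vertices of $\Gamma$.

For $x\in S_0$, multiply (3.3) by $\overline{u_x}$. With $\sigma_{xx}:=-E$, this gives the real linear equation
$$\sum_{v\in M(x)}\sigma_{xv}\,r_{[v]}=0. \tag{3.8}$$
Its coefficients are nonzero. The vertices $[v]$ in it are distinct, because $\Gamma$ has no loops or multiple edges.

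We claim that the system (3.8) has rank at least $|S_0|/2$. Root each tree of $\Gamma$, and order all vertices so that parents precede children. Let $p(x)$ be the last vertex appearing in the equation at $x$. Every vertex in that equation is either $[x]$ or is joined to $[x]$ by a lattice edge with endpoint $x$. At least two vertices appear, so $p(x)$ is not the parent of $[x]$. Two cases remain:

* $p(x)$ is a child of $[x]$;
* $p(x)=[x]$, and the other vertex in the equation is the parent of $[x]$.

In both cases, the edge from $p(x)$ to its parent is a lattice edge with endpoint $x$. Thus $x\mapsto p(x)$ is at most two-to-one. Equations with distinct last vertices are linearly independent, which proves the claim.

So $(r_v)_{v\in S_1}$ lies in a linear space of dimension at most $|S_1|-|Z_2|-\frac12|S_0|$. This space is determined by $E$ and the discrete data $(S,j,M(\cdot),(\sigma_{vw})_{vw\in A})$.

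**Step 4: dimension count.** There are finitely many possible discrete data. Fix one choice that occurs. The parameters $(E,(u_v)_{v\in S_1},(r_v)_{v\in S_1})$, subject to $u_0=1$ and the linear constraints of Step 3, form a semialgebraic set of dimension at most
$$1+(|S_1|-1)+\big(|S_1|-|Z_2|-\tfrac12|S_0|\big)=2|S_1|-|Z_2|-\tfrac12|S_0|.$$

Given these parameters, $\theta$ satisfies the following constraints. They involve pairwise disjoint sets of edges.

* Equation (3.4) determines $\theta_e$ for each $e\in A$.
* For $x\in Z_2$, equation (3.3) has codimension at least one in the two phases $\theta_{xv}$, $v\in M(x)$.
* For $x\in Z_3$, equation (3.3) has codimension at least two in the phases $\theta_{xv}$, $v\in M(x)$. Indeed, its left side is a submersion to $\mathbb C$ except where all its terms are real multiples of one another. That exceptional set has dimension $1\le|M(x)|-2$.

Each fibre therefore has dimension at most $N-|A|-|Z_2|-2|Z_3|$. By (3.6) and (3.5), the possible $\theta$ lie in a semialgebraic set of dimension at most
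$$N+2|S_1|-\tfrac12|S_0|-\big(|A|+2|Z|\big)\ \le\ N+2|S_1|-\tfrac52|S_0|\ <\ N.$$
This is a null set. Hence $m_0>0$ almost everywhere.

**Step 5: a power bound.** In the coordinates $t_e=\tan(\theta_e/2)$, the function $m_0$ is semialgebraic. So it satisfies an identity $\sum_{i=i_0}^{i_1}p_i(t)\,m_0^i=0$, with polynomials $p_i$ and $p_{i_0}\not\equiv0$. Where $0<m_0\le\varepsilon\le1$, this gives
$$|p_{i_0}(t)|\le\varepsilon\sum_{i>i_0}|p_i(t)|.$$
Multiplying by $\prod_e\cos^{2D}(\theta_e/2)$, with $D$ large, turns every $p_i$ into a trigonometric polynomial in $\theta$. Thus $|q(\theta)|\le C\varepsilon$ on this set, for a fixed trigonometric polynomial $q\not\equiv0$. Lemma 2.3 and Markov's inequality finish the proof. ∎

## 4. Spectral averaging

The exponent $\kappa$ may be small. We compensate by showing that a solution is non-negligible at the centres of many disjoint cubes. Fix an integer $n$ with $\kappa(n-3)\ge2$, and put
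$$b=2n(2R+3)+R+1.$$
Fix $\ell\ge2^{d+3}b$, large enough for Lemma 2.2. Constants in this section depend only on $d$, $\rho$ and $\delta$.

Let $\psi$ be a function on a set $\Omega$, extended by zero, and let $f=(H_\Omega-E)\psi$ with $E\in K$. Let $\mathbf a=\pm\mathbf e_j$. If $x+\mathbf a\in\Omega$, the equation at $x+\mathbf a$ gives
$$|\psi(x)|\le|f(x+\mathbf a)|+4d\max_{y\in x+\mathcal C_{\mathbf a}}|\psi(y)|,\qquad \mathcal C_{\mathbf a}=\{\mathbf a,2\mathbf a\}\cup\{\mathbf a\pm\mathbf e_i:i\ne j\}. \tag{4.1}$$
A *step in direction $\mathbf a$* moves from $x$ to a maximizing $y$. It advances coordinate $j$ by $1$ or $2$, and changes each other coordinate by at most $1$.

For a domain $\Omega$ and $x\in\Omega$, let $\mathcal T(x)$ be the set of tiles of $\Omega$ that meet $\Lambda_\ell(x)$. It has at most $3^d$ elements.

**Lemma 4.1.** *There is $c_0>0$ with the following property. Let $\Omega$ be a domain and $E\in K$. Suppose $\|(H_\Omega-E)\psi\|_\infty\le2$ and $|\psi(x)|\ge4/c_0$. Then there are sites $y_1,\dots,y_n$ with $|\psi(y_i)|\ge c_0|\psi(x)|$, such that the cubes $\Lambda_{R+1}(y_i)$ are disjoint and lie in a tile of $\mathcal T(x)$.*

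*Proof.* Put $c_0=(8d)^{-2^db}$. We make at most $2^db$ steps, starting at $x$. By (4.1), a step from a site where $|\psi|\ge4$ reduces $|\psi|$ by a factor of at most $8d$. So $|\psi|\ge c_0|\psi(x)|\ge4$ at all visited sites, and in particular they lie in $\Omega$. A step from $z$ in direction $\mathbf a$ is permitted whenever $z+\mathbf a$ lies in the tile of $z$.

For $j=1,\dots,d$ in turn, make $2^{d-j}b$ steps in direction $\pm\mathbf e_j$. Choose the sign pointing away from the nearer endpoint of the tiling interval that contains coordinate $j$ at the start of this stage. The far endpoint is initially at distance at least $2^{d+1}b$, and we advance by at most $2^db$. So all these steps are permitted, and afterwards coordinate $j$ is at distance at least $2^{d-j}b$ from both endpoints.

The later stages have $(2^{d-j}-1)b$ steps in total, and each changes coordinate $j$ by at most $1$. We therefore reach a site $z$ such that $\Lambda_b(z)$ lies in a tile of $\Omega$.

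Now make $n(2R+3)$ further steps in direction $\mathbf e_1$, and record every $(2R+3)$-th site. By the choice of $b$, the cubes of radius $R+1$ around the recorded sites are disjoint and stay in this tile. The total displacement is at most $2^{d+1}b\le\ell$, so the tile belongs to $\mathcal T(x)$. ∎

**Lemma 4.2.** *For every domain $\Omega$ and every $E\in K$, the matrix $H_\Omega-E$ is almost surely invertible.*

*Proof.* Its determinant is a trigonometric polynomial, so it suffices to show that it is not identically zero. Suppose it is. On an open set of phases where the rank is constant, choose a smooth family of unit vectors $\psi_\theta$ in the kernel. Differentiating $(H_\Omega-E)\psi_\theta=0$ and pairing with $\psi_\theta$ gives $J_e(\psi_\theta)=0$ for all $e\subset\Omega$.

Lemma 4.1, applied to a large multiple of $\psi_\theta$, gives $y$ with $\Lambda_R(y)\subset\Omega$ and $\psi_\theta(y)\ne0$. So at every point of this open set some $m_y$ vanishes. This contradicts Theorem 3. ∎

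**Proposition 4.3.** *Let $\Omega$ be a domain, $x,y\in\Omega$, $E\in K$, and $\mathcal T=\mathcal T(x)\cup\mathcal T(y)$. Fix all phases except the bulk phases of $\mathcal T$, in such a way that $\det(H_\Omega-E)$ is not identically zero. Then, for Haar measure on the bulk phases of $\mathcal T$ and all $t>0$,*
$$\operatorname{Haar}\{|G_\Omega(x,y;E)|>t\}\le C/t .$$

*Proof.* Call $z$ *eligible* if $\Lambda_{R+1}(z)$ lies in a tile of $\mathcal T$. For a bulk edge $e$ of $\mathcal T$, put
$$w_e=\min_{z_1,\dots,z_{n-3}}\ \max_i\,m_{z_i}.$$
The minimum is over eligible sites whose cubes $\Lambda_R(z_i)$ are disjoint and do not contain the edge $e$. Thus $w_e$ does not depend on $\theta_e$. There are boundedly many such families, and within each family the $m_{z_i}$ are independent. By Theorem 3, $\operatorname{Haar}\{w_e\le\varepsilon\}\le C\varepsilon^2$. Hence
$$\int w_e^{-1}\,d\mathrm{Haar}\le C. \tag{4.2}$$

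By polarization, it suffices to bound the tails of the real quantities
$$F=\langle\varphi,(H_\Omega-E)^{-1}\varphi\rangle,\qquad\varphi=\delta_x+i^k\delta_y,\quad k=0,1,2,3.$$
We may assume $t\ge8/c_0$. Put $\psi=(H_\Omega-E)^{-1}\varphi$. Then
$$|F|\le|\psi(x)|+|\psi(y)|,\qquad \partial_{\theta_e}F=-J_e(\psi).$$

Suppose $|F|>t$. Lemma 4.1, applied at $x$ or at $y$, gives eligible sites $y_1,\dots,y_n$ with disjoint cubes and $|\psi(y_i)|\ge c_0|F|/2$. Keep $n-2$ of them whose cubes contain neither $x$ nor $y$. On these cubes $\psi$ solves the homogeneous equation. Among them choose $y_i$ with the largest $m_{y_i}$. By (3.2), some edge $e\subset\Lambda_R(y_i)$ satisfies
$$|\partial_{\theta_e}F|\ge c\,m_{y_i}F^2\ge c\,w_eF^2 .$$
The second inequality holds because the other $n-3$ retained sites form one of the families in the definition of $w_e$. Therefore, almost everywhere,
$$1_{\{|F|>t\}}\le C\sum_e\frac1{w_e}\,\frac{|\partial_{\theta_e}F|}{F^2}\,1_{\{|F|>t\}}, \tag{4.3}$$
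where $e$ runs over the boundedly many bulk edges of $\mathcal T$.

By Cramer's rule, $F$ is a ratio of trigonometric polynomials of degree at most one in $\theta_e$. As a function of $\theta_e$, it is therefore constant or takes each value at most twice. A change of variables gives
$$\int_0^{2\pi}\frac{|\partial_{\theta_e}F|}{F^2}1_{\{|F|>t\}}\,d\theta_e\le2\int_{|u|>t}\frac{du}{u^2}=\frac4t .$$
Integrate each term of (4.3) over $\theta_e$ first, and then use (4.2). ∎

Combining this with Lemmas 2.2(a) and 4.2, we get for $E\in K$, $0<s<1$ and $\mathcal T=\mathcal T(x)\cup\mathcal T(y)$:
$$\mathbb E_{\mathcal T}1_{\{|G_\Omega(x,y;E)|>t\}}\le C/t,\qquad \mathbb E_{\mathcal T}|G_\Omega(x,y;E)|^s\le C_s\qquad\text{a.s.} \tag{4.4}$$

Let $\mu_y^\Omega$ be the spectral measure of $H_\Omega$ for $\delta_y$, and let $K^\circ$ be the interior of $K$.

**Corollary 4.4 (conditional spectral averaging).** *Let $\Phi\ge0$ be a measurable function on $K^\circ$. It may depend on all phases other than the bulk phases of $\mathcal T(y)$. Then*
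$$\mathbb E_{\mathcal T(y)}\int_{K^\circ}\Phi\,d\mu_y^\Omega\le C\int_{K^\circ}\Phi(E)\,dE .$$

*Proof.* Fix the other phases. The determinant condition in Proposition 4.3 then holds for all but finitely many $E$. Near an eigenvalue $\lambda$,
$$G_\Omega(y,y;E)=\frac{\mu_y^\Omega(\{\lambda\})}{\lambda-E}+O(1).$$
So, for every open interval $I\subset K$,
$$\mu_y^\Omega(I)\le\liminf_{t\to\infty}\frac t2\,\big|\{E\in I:|G_\Omega(y,y;E)|>t\}\big| .$$
By Fatou's lemma, Fubini's theorem and Proposition 4.3, the Haar average of $\mu_y^\Omega(I)$ is at most $C|I|$. The averaged measure therefore has a bounded density on $K^\circ$. Now apply Lemma 2.2(a). ∎

**Proof of Theorem 1.** We may assume $\delta\le1$. Apply the results above with $\delta/2$ in place of $\delta$, using a tiling for which $\Lambda$ is a domain. The first bound follows from (4.4), and it is trivial for $|E|>2d+1$. The second follows from Corollary 4.4, because $\operatorname{tr}1_I(H_\Lambda)=\sum_{y\in\Lambda}\mu_y^\Lambda(I)$ and $\|H_\Lambda\|\le2d$. ∎

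## 5. Approximate eigenfunctions at an edge are rare

Fix a spectral edge $E_*$. By symmetry we may assume that $(E_*,E_*+g)\cap\Sigma=\emptyset$ for some $g>0$. By Lemma 2.1, $E_*\ne0$. Take $\delta=|E_*|/2$, so that $E_*\in K^\circ$. Constants may now depend on $g$ as well.

**Proposition 5.1.** *Let $N>0$. For all sufficiently large $L$ and all $x$, with probability at least $1-L^{-N}$,*
$$\|(H-E_*)\psi\|\ge L^{-1/2}\|\psi\|\quad\text{for all $\psi$ supported in }\Lambda_L(x). \tag{5.1}$$

*Proof.* Let $\tau\in(0,1)$, to be chosen later. Call $a\in\mathbb T$ *regular* if, for every $0<t\le\tau$, the set $[a-t,a+t]\setminus\operatorname{supp}\rho$ has length at most $t/8$. Call a site $y$ *good* if $m_y\ge\tau$ and all the variables $\omega$ attached to edges or plaquettes in $\Lambda_{R+1}(y)$ are regular.

By Theorem 3 and the Lebesgue density theorem,
$$p(\tau):=\sup_y\mathbb P(y\text{ is not good})\longrightarrow0\qquad(\tau\to0).$$
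By gauge invariance, whether $y$ is good depends only on the variables $\omega$ in $\Lambda_{R+1}(y)$. So these events are independent for disjoint cubes.

Fix an allowed configuration. Let $\psi$ be a unit vector supported in $\Lambda_L(x)$. Put $f=(H-E_*)\psi$, and suppose $\|f\|\le\eta$, where $0<\eta\le\tau^2$.

**Step 1: the current near good sites is small.** Let $\mathcal G$ be the set of edges lying in $\Lambda_R(y)$ for some good $y$. We show that
$$\sum_{e\in\mathcal G}|J_e(\psi)|\le C\sqrt\eta. \tag{5.2}$$

Split $\mathcal G$ into $d2^d$ classes, according to the direction of the edge and the parities of the coordinates of its initial point. No two edges in a class share a plaquette. Fix a class $\mathcal G'$ and put $t=\sqrt\eta\le\tau$.

Changing one phase affects at most two variables $\omega$, and for $e\in\mathcal G'$ these are regular. So, for each $e\in\mathcal G'$ with $J_e(\psi)\ne0$, we can choose $t_e$ with the sign of $J_e(\psi)$ and with $t/2\le|t_e|\le t$, such that adding $t_e$ to $\theta_e$ keeps the affected variables in $\operatorname{supp}\rho$. Indeed, the excluded values of $t_e$ have measure at most $t/4$.

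Making all these changes gives an allowed configuration. Call its operator $H'$. Then $\|H'-H\|\le2dt$, and Taylor's formula gives
$$\langle\psi,(H'-H)\psi\rangle\ge\frac t2\sum_{e\in\mathcal G'}|J_e(\psi)|-dt^2 .$$
The spectrum of $H'$ lies in $\Sigma$, so it avoids $(E_*,E_*+g)$. Hence $g(H'-E_*)\le(H'-E_*)^2$. Evaluating this on $\psi$ gives
$$g\Big(\frac t2\sum_{e\in\mathcal G'}|J_e(\psi)|-dt^2-\eta\Big)\le(\eta+2dt)^2 .$$
Since $\eta=t^2\le1$, summing over the classes proves (5.2).

**Step 2: the mass on good sites is small.** Write $\|\cdot\|_y$ for the norm of $\ell^2(\Lambda_R(y))$. There is a function $\phi$ on $\Lambda_R(y)$ with
$$(H-E_*)\phi=f\ \text{ on }\Lambda_{R-1}(y),\qquad\|\phi\|_y\le C\|f\|_y .$$
To construct it, set $\phi=0$ outside $\Lambda_{R-1}(y)+\mathbf e_1$. Then solve the equation at $z\in\Lambda_{R-1}(y)$ for $\phi(z+\mathbf e_1)$, in order of increasing $z_1$.

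Apply (3.2) to $\psi-\phi$. For good $y$ this yields
$$\tau|\psi(y)|^2\le2\sum_{e\subset\Lambda_R(y)}|J_e(\psi)|+C\big(\|\psi\|_y\|f\|_y+\|f\|_y^2\big).$$
Sum over good $y$, and use (5.2) and the Cauchy–Schwarz inequality. We get
$$\sum_{y\text{ good}}|\psi(y)|^2\le C\tau^{-1}\sqrt\eta. \tag{5.3}$$

**Step 3: good sites control all sites.** Consider all paths that start in $\Lambda_L(x)$ and have $k\ge1$ increments, each in $\mathcal C_{\mathbf e_1}$. There are $(2L+1)^d(2d)^k$ of them. Each contains at least $k/(2R+3)$ sites whose cubes of radius $R+1$ are disjoint. So every such path contains a good site, except on an event of probability at most
$$(2L+1)^d\big(2d\,p(\tau)^{1/(2R+3)}\big)^k. \tag{5.4}$$

Outside that event, iterate (4.1), with $\Omega=\mathbb Z^d$, from any $z\in\Lambda_L(x)$ until a good site is reached. This gives
$$|\psi(z)|\le(4d)^k\Big(\max_{y\in\Lambda_{2k}(z),\ y\text{ good}}|\psi(y)|+\max_{\Lambda_{2k}(z)}|f|\Big).$$
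Square, sum over $z$, and use (5.3). With $D=32d^25^d$ we obtain
$$1\le D^k\Big(\sum_{y\text{ good}}|\psi(y)|^2+\eta^2\Big)\le C\tau^{-1}D^k\sqrt\eta. \tag{5.5}$$

Take $k=\lceil\log L/(8\log D)\rceil$. Choose $\tau$, independently of $L$, so small that (5.4) is at most $L^{-N}$ for large $L$. With $\eta=L^{-1/2}$, the right side of (5.5) is $O(L^{-1/8})$. So for large $L$ no such $\psi$ exists, which proves (5.1). ∎

## 6. Decay of fractional moments

From now on $s=1/5$, and all tiles are cubes of side $\ell$. Let $B_r(x)$ be the union of the tiles meeting $\Lambda_r(x)$. It is a box, and
$$\Lambda_r(x)\subset B_r(x)\subset\Lambda_{r+\ell-1}(x).$$
We omit the energy from the notation when it is fixed.

**Lemma 6.1.** *Let $E\in K$. Let $X$ be an entry of the Green function of a domain, or a product of two such entries for disjoint domains. Then, for every domain $\Omega$ and all $x,y\in\Omega$,*
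$$\mathbb E\big[|G_\Omega(x,y)|^s|X|^s\big]\le C\,\mathbb E|X|^s .$$
*The constant does not depend on the domains, the sites or $E$.*

*Proof.* Let $\mathcal T=\mathcal T(x)\cup\mathcal T(y)$. As a function of the boundedly many bulk phases of $\mathcal T$, we have $X=p/q$, where $p$ and $q$ have degree at most one in each variable. Almost surely $q\not\equiv0$, and we may assume $p\not\equiv0$. Since $2s<1/2$, Lemmas 2.2(a) and 2.3 give
$$\big(\mathbb E_{\mathcal T}|X|^{2s}\big)^{1/2}\le C\frac{\|p\|^s}{\|q\|^s},\qquad \mathbb E_{\mathcal T}|X|^s\ge\frac{c}{\|q\|^s\,\mathbb E_{\mathcal T}|p|^{-s}}\ge c'\frac{\|p\|^s}{\|q\|^s}.$$
Now apply the Cauchy–Schwarz inequality for $\mathbb E_{\mathcal T}$, and use (4.4) with exponent $2s$. ∎

**Lemma 6.2.** *Let $L$ be sufficiently large, $|E-E_*|<\frac14L^{-1/2}$, and $B=B_L(x)$. If $u\in B$ has a neighbour outside $B$, then $\mathbb E|G_B(x,u;E)|^s\le CL^{-3d}$.*

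*Proof.* We use a Combes–Thomas argument [6] on the event (5.1), with $N=6d$. Put $a=(16d\sqrt L)^{-1}$, and let $W$ be multiplication by $e^{-a|z-x|}$. Then
$$\|WHW^{-1}-H\|\le2d(e^a-1)\le\tfrac14L^{-1/2}.$$
Let $\psi=1_{\Lambda_L(x)}G_B(\cdot,u)$. Since $u\notin\Lambda_{L-1}(x)$, the function $(H-E)\psi$ vanishes on $\Lambda_{L-1}(x)$. By (5.1),
$$L^{-1/2}\|W\psi\|\le\|(H-E_*)W\psi\|\le\|W(H-E)\psi\|+\tfrac12L^{-1/2}\|W\psi\| .$$
Hence $|G_B(x,u)|\le\|W\psi\|\le C\sqrt L\,e^{-aL}\|\psi\|$.

By (4.4), $\mathbb E\|\psi\|^s\le CL^d$. So the event (5.1) contributes at most $CL^{d+1}e^{-c\sqrt L}$ to the expectation. By Cauchy–Schwarz and (4.4), its complement contributes at most $CL^{-3d}$. ∎

**Proposition 6.3.** *There are an open interval $I$ with $E_*\in I\subset K^\circ$, and constants $C,c>0$, such that*
$$\mathbb E|G_\Omega(x,y;E)|^s\le Ce^{-cr}$$
*whenever $E\in I$, $\Omega$ is a domain, $y\in\Omega$ and $\Lambda_r(x)\subset\Omega\setminus\{y\}$.*

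*Proof.* Let $L$ be large, $L'=L+\ell$, and $|E-E_*|<\frac14L^{-1/2}$. Put $\gamma(z)=\mathbb E|G_\Omega(z,y)|^s$.

Suppose $\Lambda_{L'}(z)\subset\Omega\setminus\{y\}$. Let $B=B_L(z)$ and $\Omega'=\Omega\setminus B$. Both are domains. Let $\partial$ be the set of adjacent pairs $(u,u')\in B\times\Omega'$, so that $|\partial|\le CL^{d-1}$. The resolvent identity gives, for $u',v'\in\Omega'$,
$$|G_\Omega(z,y)|\le\sum_{(u,u')\in\partial}|G_B(z,u)|\,|G_\Omega(u',y)|, \tag{6.1}$$
$$|G_\Omega(u',y)|\le|G_{\Omega'}(u',y)|+\sum_{(v,v')\in\partial}|G_\Omega(u',v)|\,|G_{\Omega'}(v',y)|, \tag{6.2}$$
$$|G_{\Omega'}(v',y)|\le|G_\Omega(v',y)|+\sum_{(w,w')\in\partial}|G_{\Omega'}(v',w')|\,|G_\Omega(w,y)|. \tag{6.3}$$

By (6.1) and (6.2),
$$\gamma(z)\le\sum_{(u,u'),(v,v')\in\partial}\mathbb E\Big[|G_B(z,u)|^s\big(1+|G_\Omega(u',v)|^s\big)|G_{\Omega'}(v',y)|^s\Big].$$
Remove the middle factor by Lemma 6.1. Separate the other two factors by Lemma 2.2(b), and apply Lemma 6.2. This gives
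$$\gamma(z)\le C|\partial|^2L^{-3d}\max_{(v,v')\in\partial}\mathbb E|G_{\Omega'}(v',y)|^s .$$
By (6.3) and Lemma 6.1, the maximum is at most $C|\partial|\max_{\Lambda_{L'}(z)}\gamma$. Altogether,
$$\gamma(z)\le CL^{-3}\max_{\Lambda_{L'}(z)}\gamma,$$
with $C$ independent of $L$.

Fix $L$ so large that $CL^{-3}\le\frac12$ and $I=\{E:|E-E_*|<\frac14L^{-1/2}\}$ lies in $K^\circ$. Starting at $x$, we can iterate the inequality $\lfloor r/L'\rfloor$ times. Since $\gamma$ is bounded by (4.4), the claim follows. ∎

## 7. Eigenfunction correlators: proof of Theorem 2

We now carry out the argument of [12]. Let $I$ be the interval from Proposition 6.3. For a domain $\Omega$, let $P_\lambda$ be the eigenprojections of $H_\Omega$, and put
$$Q_\Omega(x,y)=\sum_{\lambda\in I}|P_\lambda(x,y)|\le1 .$$

Suppose $|x-y|>4\ell$. Put $r=\lfloor|x-y|/2\rfloor$ and $B=B_r(x)$, and let $\Omega$ be any domain containing $B$ and $y$. The tiles of $\mathcal T(y)$ are disjoint from $B$, so $H_B$ does not depend on their bulk phases. Let $\partial$ be the set of adjacent pairs $(u,u')\in B\times(\Omega\setminus B)$.

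By Corollary 4.4, almost surely $\mu_y^\Omega(I\cap\sigma(H_B))=0$. So eigenvalues lying in $\sigma(H_B)$ do not contribute to $Q_\Omega(x,y)$. For any other eigenvalue $\lambda$, restricting the equation $(H_\Omega-\lambda)P_\lambda\delta_y=0$ to $B$ gives
$$|P_\lambda(x,y)|\le\sum_{(u,u')\in\partial}|G_B(x,u;\lambda)|\,|P_\lambda(u',y)| .$$
Put $\beta=s/2$. Raise this inequality to the power $\beta$ and multiply by $|P_\lambda(x,y)|^{1-\beta}$. Since $|P_\lambda(z,y)|^2\le P_\lambda(z,z)P_\lambda(y,y)$, we get
$$|P_\lambda(x,y)|\le\sum_{(u,u')\in\partial}\Big(|G_B(x,u;\lambda)|^{s}P_\lambda(y,y)\Big)^{1/2}\Big(P_\lambda(x,x)^{1-\beta}P_\lambda(u',u')^{\beta}\Big)^{1/2}.$$
By Hölder's inequality, $\sum_\lambda P_\lambda(x,x)^{1-\beta}P_\lambda(u',u')^\beta\le1$. So the Cauchy–Schwarz inequality in $\lambda$ gives
$$Q_\Omega(x,y)\le\sum_{(u,u')\in\partial}\Big(\int_I|G_B(x,u;\lambda)|^s\,d\mu_y^\Omega(\lambda)\Big)^{1/2}.$$

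The integrand does not depend on the bulk phases of $\mathcal T(y)$. Jensen's inequality and Corollary 4.4 therefore give
$$\mathbb EQ_\Omega(x,y)\le C\sum_{(u,u')\in\partial}\Big(\int_I\mathbb E|G_B(x,u;E)|^s\,dE\Big)^{1/2}.$$
Here $|\partial|\le Cr^{d-1}$ and $\Lambda_{r-1}(x)\subset B\setminus\{u\}$. By Proposition 6.3,
$$\mathbb EQ_\Omega(x,y)\le Ce^{-c|x-y|}, \tag{7.1}$$
uniformly in $\Omega$. After increasing $C$, this also holds for $|x-y|\le4\ell$.

Let $Q(x,y)$ be the supremum in Theorem 2. It is the total variation on $I$ of the spectral measure of $H$ for the pair $\delta_x,\delta_y$. Let $\Omega$ increase to $\mathbb Z^d$. Then $H_\Omega\to H$ strongly, so the spectral measures converge weakly. Total variation on an open set is lower semicontinuous under weak convergence. Hence $Q\le\liminf Q_\Omega$, and (7.1) with Fatou's lemma proves the bound in Theorem 2.

It follows that almost surely
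$$\sum_ye^{c|x-y|/2}Q(x,y)<\infty\qquad\text{for every }x.$$
Each orbit $\{e^{-itH}1_I(H)\delta_x:t\in\mathbb R\}$ is then precompact in $\ell^2(\mathbb Z^d)$. By the RAGE theorem, a vector with precompact orbit lies in the pure point subspace. So the spectrum of $H$ in $I$ is pure point.

Finally, let $\lambda\in I$ be an eigenvalue of $H$, with eigenprojection $\Pi_\lambda$. Since $|\Pi_\lambda(y,x)|\le Q(x,y)$, every vector $\Pi_\lambda\delta_x$ decays exponentially. These vectors span a dense subspace of the eigenspace. The Gram–Schmidt process gives the required orthonormal basis. ∎
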